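\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{lmodern}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\cc{\mathcal{C}}
\def\mm{\mathfrak{m}}
\def\bq{\mathbf{q}}
\def\bQ{\mathbf{Q}}
\def\ve{\varepsilon}
\def\dd{\mathrm{d}}
\def\diam{\mathrm{diam}}

\title{Stable carpets in Brownian geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We remove from a random quadrangulation a family of balls with independent radii. For every
$\alpha\in[7/6,2)$, we give a distribution of the radii for which the large connected components of what
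remains converge, for their intrinsic metric, to the $\alpha$-stable carpet or gasket. Thus every stable
carpet is a scaling limit of percolation clusters in uniform quadrangulations. We also prove that the
chemical distance exponent of these clusters is $5/(2\alpha+1)$.
\end{abstract}

\section{Introduction}

This paper relates two kinds of continuous random geometry. The first one is the Brownian sphere, which
describes large uniform quadrangulations \cite{Uniqueness,Mie}. The second one is the family of spaces
$\mathcal{S}_\alpha$, $1<\alpha<2$, which describe random planar maps with large faces. These spaces appeared as
subsequential limits in the work of Le Gall and Miermont \cite{LGM}, and their uniqueness was proved by Curien,
Miermont and Riera \cite{CMR}. The space $\mathcal{S}_\alpha$ has dimension $2\alpha$. For $\alpha\geq 3/2$ it is
homeomorphic to the Sierpinski carpet and is called the stable carpet, and for $\alpha<3/2$ it is called the
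stable gasket. We show that the second family can be cut out of the first model by removing independent
metric balls.

Let $Q$ be a critical Boltzmann quadrangulation. This means that each rooted planar quadrangulation with
$N\geq1$ faces has probability $3\cdot12^{-N}$, so that $Q$ is uniform given its number of faces $|Q|$. We write
$d_Q$ for the graph distance. We color the vertices in black and white, in such a way that the origin of the root
edge is black and neighbors have different colors. Each vertex $u$ receives an independent copy $\rho_u$ of a random
variable $\rho$ with values in $\Z_+$. A black vertex $v$ is \emph{removed} if
$$\rho_u\geq1\quad\hbox{and}\quad d_Q(u,v)\leq\rho_u\qquad\hbox{for some vertex }u.$$
An edge is \emph{vacant} if its black endpoint is not removed. Equivalently, for each $u$ with $\rho_u\geq1$ we delete
the ball centered at $u$ of radius $\rho_u$ or $\rho_u-1$, whichever has a black outer layer. The connected components
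of the graph of vacant edges are the \emph{vacant clusters}. We let $\cc$ be the cluster of the root edge
($\cc=\varnothing$ if this edge is not vacant), $\#\cc$ its number of vertices, and $d_\cc$ its own graph distance.

\begin{theorem}\label{main-th}
Let $\alpha\in[7/6,2)$, and set
\begin{equation}\label{param}
\sigma=\frac{10}{2\alpha+1},\qquad c=\Big(\frac{\sigma(5-\sigma)}{6}\Big)^2-1.
\end{equation}
For every large enough integer $K$, there is a number $p_c=p_c(c,K)\in(c(K+2)^{-4},1)$ with the following property.
Assume that
\begin{equation}\label{law}
\P(\rho\geq1)=p,\qquad \P(\rho\geq i)=\frac{c}{(i+K)^4}\quad\hbox{for }i\geq2,
\end{equation}
where $p$ is any number in $[c(K+2)^{-4},p_c)$ if $\alpha>3/2$, and $p=p_c$ if $\alpha\leq3/2$. Then there is a constant
$\kappa>0$ such that, under $\P(\cdot\mid\#\cc=n)$, the vertex set of $\cc$, equipped with the distance
$\kappa\,n^{-1/(2\alpha)}d_\cc$ and the uniform probability measure, converges in law to $\mathcal{S}_\alpha$ in the
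Gromov-Hausdorff-Prokhorov sense.
\end{theorem}

Our second result describes how the cluster sits in the quadrangulation. We write $\diam_Q(\cc)$ and $\diam_\cc(\cc)$
for its diameters with respect to $d_Q$ and $d_\cc$.

\begin{theorem}\label{ambient-th}
Under the assumptions of Theorem \ref{main-th}, set $D=10\alpha/(2\alpha+1)$ and $L=n^{1/D}$. The following holds under
$\P(\cdot\mid n\leq\#\cc<2n)$ as $n\to\infty$.
\begin{enumerate}
\item[\rm(i)] The random variables
$$\frac{|Q|}{L^4},\qquad\frac{\diam_Q(\cc)}{L},\qquad\frac{\diam_\cc(\cc)}{L^{5/(2\alpha+1)}}$$
are tight in $(0,\infty)$.
\item[\rm(ii)] The laws of $Q$, equipped with the distance $(9/(8|Q|))^{1/4}d_Q$, are tight. Each of their limit points is
absolutely continuous with respect to the law of the standard Brownian sphere.
\end{enumerate}
\end{theorem}

We make a few comments. By (ii), the conditioning does not take $Q$ out of Brownian geometry. In the other direction,
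Corollary \ref{largest} below shows that a quadrangulation with about $N$ faces contains such a cluster, with about
$N^{D/4}$ vertices, with probability bounded away from zero. The power $4$ in \eqref{law} is the dimension of the Brownian
sphere. With this power, the balls of macroscopic radius form in the limit a scale invariant Poisson soup, whose intensity
is a multiple of $\mathrm{Vol}(\dd x)\,r^{-5}\dd r$.

When $c$ grows from $0$ to $49/576$ and $p<p_c$, the index $\alpha$ decreases from $2$ to $3/2$, and no parameter has to be
tuned. The value $p=p_c$ selects the other root $5-\sigma$ of the equation for $c$ in \eqref{param}. The special form of
\eqref{law} plays no role: we prove both theorems for all distributions with tail $c\,i^{-4}+O(i^{-5})$ that satisfy the
positivity condition of Definition \ref{def-phase}.

By Theorem \ref{ambient-th} (i), a cluster of diameter $L$ in $Q$ has about $L^D$ vertices, and the distances inside it are of
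order $L^{5/(2\alpha+1)}$. The chemical distance exponent $5/(2\alpha+1)$ ranges over $(1,5/4]$ for the carpets and over
$(5/4,3/2]$ for the gaskets. For comparison, the intrinsic metric of critical percolation on the planar lattice has a scaling
limit \cite{DMMY}, but its exponent is not known.

We prove that $\cc$ converges for its own metric, and that it stays macroscopic for the metric of $Q$. We do not prove that the
two limits are homeomorphic.

\medskip
\noindent{\bf Open problem.} {\it Show that, for $\alpha\geq3/2$, the inclusion of $\cc$ in $Q$ converges to a homeomorphism from
$\mathcal{S}_\alpha$ onto a subset of the Brownian sphere.}
\medskip

We now turn to earlier work. Our starting point is Le Gall's paper \cite{Stars} on geodesic stars. A main tool there is that one or two
hulls can be cut out of the Brownian sphere and are then independent of the rest, given their boundary sizes. That paper also
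proposes to study other exceptional sets of the Brownian sphere. Here we cut out balls at all scales at once, and the exceptional
set is what survives. We do not consider the question on stars with five arms raised in \cite{Stars}.

Theorem \ref{main-th} is a metric counterpart of the theorem of Sheffield and Werner \cite{SW}, who obtained the simple conformal loop
ensembles from clusters of Brownian loops. General scale invariant soups in Euclidean space are studied in \cite{BC,NW}. Maps
with large faces were known to arise as gaskets of $O(n)$ loop models \cite{LGM,BBG}, but there the underlying map is biased by the
loop model and is not uniform. Bernardi, Curien and Miermont \cite{BCM} observed that the clusters of Bernoulli percolation are
Boltzmann maps, and we borrow this idea. On uniform maps, Bernoulli percolation yields only one index below $2$, namely $7/6$
\cite{BCM,CR}. Curien and Richier \cite{CR} showed that critical percolation turns a map of index $\alpha>3/2$ into a map of index
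$(2\alpha+3)/(4\alpha-2)$. In our notation, their duality is the symmetry $\sigma\leftrightarrow5-\sigma$. As far as we know, no
stable carpet had been obtained from an independent percolation process on uniform maps.

The proof runs as follows. The cluster is a Boltzmann map, so that by \cite{CMR} it suffices to find the index of its face weights.
We cannot compute these weights. However, the partition function of Boltzmann maps with a boundary is the total weight of the
quadrangulations whose boundary is hit by no ball, and the probability of this event only involves the distances of the vertices to the
boundary. Labeled trees then lead to a recursion of the type studied by Bouttier, Di Francesco and Guitter \cite{BDG1,BDG2}, which is a
discrete form of
$$u''=3\,(c\,x^{-4}-u^2).$$
This equation has a solution $Ax^{-2}$ with $A\geq0$. Its linearization there has solutions $x^{\nu}$ and $x^{1-\nu}$, where
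$\nu(1-\nu)=6A$. The index $\alpha$ comes from the competition between these two powers, and the bound $c\leq49/576$ says that $6A$ does not
exceed the constant $1/4$ of Hardy's inequality. A perturbation of the same recursion gives the number of quadrangles inside the faces
of $\cc$, and Theorem \ref{ambient-th} follows by re-rooting.

Section \ref{sec-preli} collects known facts. Section \ref{sec-cluster} identifies the law of the cluster and derives the recursion.
Section \ref{sec-key} contains the key estimate, from which Theorem \ref{main-th} is deduced in Section \ref{sec-proof1}. Sections
\ref{sec-volume} and \ref{sec-proof2} deal with Theorem \ref{ambient-th}. One technical lemma is proved in the Appendix.

\section{Preliminaries}\label{sec-preli}

All maps are planar, bipartite and rooted at an oriented edge, whose origin is black. The letters $C,C',\ldots$ denote positive
constants, which may depend on the law of $\rho$ and change from line to line. We write $f\asymp g$ when $f/g$ stays between two such
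constants.

\subsection{Quadrangulations}\label{sec-quad}

Tutte's formula gives $\P(|Q|=N)\asymp N^{-5/2}$. Under $\P(\cdot\mid|Q|=N)$, the vertex set of $Q$, with the distance $(9/(8N))^{1/4}d_Q$
and the uniform measure, converges in law to the standard Brownian sphere for the Gromov-Hausdorff-Prokhorov topology
(\cite{Uniqueness,Mie} and \cite[Theorem 7]{Disks}). The limit is homeomorphic to the two-dimensional sphere \cite{LGP}, and its volume
measure has no atoms.

\begin{lemma}\label{no-neck}
Let $\mathcal{A}_{\ve,\delta}$ be the event that $Q$ has a connected subgraph of $d_Q$-diameter at most $\ve|Q|^{1/4}$, two of whose
faces each contain at least $\delta|Q|$ vertices in their interior. Then, for every $\delta>0$,
$$\lim_{\ve\to0}\limsup_{N\to\infty}\P(\mathcal{A}_{\ve,\delta}\mid|Q|=N)=0.$$
\end{lemma}

\proof We may assume that the convergence holds almost surely, inside a common metric space. It is enough to exclude that, along a
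subsequence, there are such subgraphs which shrink to a point $x$ of the limit. In that case, since $x$ is not an atom, we can choose one
vertex in each of the two faces so that these vertices converge, along a further subsequence, to points different from $x$. Join these
points by a path that avoids $x$. This path can be approximated by a chain of short discrete geodesics, which for large $N$ does not meet
the subgraph. This is a contradiction. \endproof

We use the Cori-Vauquelin-Schaeffer bijection in the following form \cite{CS}. Rooted quadrangulations correspond to plane trees with at
least one edge and with positive integer labels, such that the root has label $1$ and the labels of neighbors differ by at most $1$. The
vertices of the tree are those of the quadrangulation other than the origin of the root edge, and the labels are the distances to this
origin. The edges of the tree correspond to the faces. An edge with labels $(i,i)$ corresponds to a face with labels $(i-1,i,i-1,i)$, and an
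edge with labels $(i,i+1)$ to a face with labels $(i-1,i,i+1,i)$.

\subsection{Boltzmann maps}\label{sec-boltz}

Let $\bq=(q_k)_{k\geq1}$ be nonnegative numbers with $q_2>0$. The weight $w_\bq(\mm)$ of a map $\mm$ is the product of $q_{\deg(f)/2}$ over its
faces $f$, and $\bq$ is called admissible if the total weight of all maps is finite. We recall the following facts about an admissible
sequence. The first three are collected in \cite[Section 2]{CR}, and go back to \cite{MM,BCM,BBG,BDG3,JS}.

\begin{enumerate}
\item[(B1)] The equation $Z=1+\sum_k\binom{2k-1}{k}q_kZ^k$ has a smallest positive solution $Z$. The formulas $\mu(0)=1/Z$ and
$\mu(k)=\binom{2k-1}{k}q_kZ^{k-1}$ define a probability measure with mean at most $1$. We denote its generating function by $g_\mu$.

\item[(B2)] Let $W_\ell(\bq)$ be the total weight of the maps whose root face has degree $2\ell$, when this face receives no weight, and
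$W_0(\bq)=1$. Then
\begin{equation}\label{disk}
W_\ell(\bq)=\binom{2\ell}{\ell}Z^{\ell+1}\int_0^1x^\ell\,(1-g_\mu'(x))\,\dd x.
\end{equation}
In particular, $W_\ell(\bq)(4Z)^{-\ell}$ is nonincreasing, and $W_\ell(\bq)^{1/\ell}\to4Z$.

\item[(B3)] Consider a Galton-Watson tree with offspring distribution $\mu$, and let $n\geq3$. The total weight of the maps with $n$ vertices is
a constant times $n^{-1}$ times the probability that the tree has $n-1$ leaves. Under $w_\bq$ conditioned on $n$ vertices, the multiset of the
half-degrees of the faces is distributed as the multiset of the nonzero offspring numbers of the tree conditioned on $n-1$ leaves.

\item[(B4)] (\cite[Theorem 1.1]{CMR}.) Suppose that, for some $\alpha\in(1,2)$,
\begin{equation}\label{nongeneric}
g_\mu(x)-x\sim C(1-x)^\alpha\qquad\hbox{as }x\uparrow1.
\end{equation}
Then, under $w_\bq$ conditioned on $n$ vertices, the map with its uniform measure and its graph distance multiplied by
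$\kappa\,n^{-1/(2\alpha)}$ converges in law to $\mathcal{S}_\alpha$, for a suitable constant $\kappa$.
\end{enumerate}

Note that \eqref{nongeneric} implies that $\mu$ has mean $1$ and that $\mu([k,\infty))\sim C'k^{-\alpha}$. For this and for the other Tauberian
theorems used below, we refer to \cite[Sections 1.7 and 8.1]{BGT}.

\section{Vacant clusters}\label{sec-cluster}

In this section, the law of $\rho$ is arbitrary, except that $\P(\rho=0)>0$. We set
$$t_i=\P(\rho<i)\quad\hbox{for }i\geq1,\qquad t_0=t_1.$$

\subsection{Fillings}

A quadrangulation with a boundary is a map whose faces have degree $4$, except possibly for the root face. The latter is called the external face.
Once its vertices carry radii, we define removed vertices and vacant edges as in the introduction, using its own graph distance.

A \emph{filling} of half-perimeter $k$ is a quadrangulation with at least one inner face, whose boundary is a simple cycle of length $2k$, and whose
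inner vertices carry radii, such that:
\begin{enumerate}
\item[(a)] no black vertex of the boundary is removed;
\item[(b)] no inner edge with an endpoint on the boundary is vacant.
\end{enumerate}
Here the boundary vertices have radius $0$. The \emph{volume} of a filling is its number $X$ of inner faces. Its weight is $12^{-X}$ times the probability of
its inner radii. For $\omega\in(0,1]$, we set
$$q^\omega_k=t_1^{k-1}\sum\omega^X\times\hbox{weight},$$
where the sum is over all fillings of half-perimeter $k$. We write $\bq^\omega=(q_k^\omega)_{k\geq1}$ and $\bq=\bq^1$. A single quadrangle is a filling, so that
$q_2^\omega>0$.

If $u$ is a vertex of a quadrangulation with a boundary, we let $h(u)$ be its distance to the set of black vertices of the boundary.

\begin{proposition}\label{prop-boltz}
For every map $\mm$ with at least one edge,
\begin{equation}\label{law-cluster}
\P(\cc=\mm)=3\,t_1^2\,w_\bq(\mm).
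\end{equation}
Given $\cc$, the contents of its faces are independent fillings, each chosen with probability proportional to its weight. The sequences $\bq^\omega$ are admissible,
and for $\ell\geq1$,
\begin{equation}\label{no-hit}
(\omega t_1)^{\ell+1}\,W_\ell(\bq^\omega)=\sum12^{-X}\prod_u\omega\,t_{h(u)},
\end{equation}
where the sum is over all quadrangulations with a boundary of length $2\ell$, $X$ is the number of inner faces, and the product is over all vertices.
\end{proposition}

\proof Fix a black corner in each face of $\mm$. A quadrangulation that contains $\mm$ as a rooted submap is obtained in a unique way by gluing a quadrangulation with
a simple boundary into each face of $\mm$. We determine the radii for which $\cc=\mm$. First, the vertices of $\mm$ must have radius $0$, since each of them is within
distance $1$ of a black vertex of $\mm$.

Next, let $u$ be an inner vertex of one of the pieces, and define $h(u)$ in this piece. Consider a path from $u$ to a black vertex, and assume that it meets $\mm$. Then its
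length is at least $h(u)$. Indeed, if the first vertex of $\mm$ on the path is white, the path makes at least one more step, and this vertex has a black neighbor on the
boundary of the piece. Hence $u$ removes no black vertex of $\mm$ if and only if $\rho_u<h(u)$. In that case it removes the same vertices in $Q$ as in the piece. It follows
that $\cc=\mm$ if and only if the vertices of $\mm$ have radius $0$ and all pieces are fillings.

By Euler's formula, $\mm$ has $2+\sum_f(\deg(f)/2-1)$ vertices, and each of them contributes a factor $t_1$. This gives \eqref{law-cluster} and the conditional law of the
fillings. It also shows that $\bq$, and therefore $\bq^\omega$, is admissible.

Now take a quadrangulation with a boundary of length $2\ell$, and give its vertices independent radii. The probability that no black vertex of the boundary is removed is
$\prod_ut_{h(u)}$. On this event, we apply the same decomposition to the cluster of the boundary, leaving the external face empty. We get
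$$t_1^{\ell+1}\,W_\ell(\bq^\omega)=\sum(\omega/12)^X\prod_ut_{h(u)}.$$
This is \eqref{no-hit}, because the quadrangulation has $X+\ell+1$ vertices. \endproof

From now on, $Z$ and $\mu$ are associated with $\bq$ as in (B1), and $Z_\omega$ is associated with $\bq^\omega$. We set
$$G_\omega(x)=\sum_{\ell\geq0}(\omega t_1)^{\ell+1}W_\ell(\bq^\omega)\,x^\ell,\qquad z(\omega)=\inf\{z>0:G_\omega(1/(2z))<\infty\}.$$
By (B2),
\begin{equation}\label{radius}
z(\omega)=2\,\omega\,t_1Z_\omega.
\end{equation}

\subsection{Labeled trees}

For $z>0$ and a positive sequence $y=(y_i)_{i\geq0}$, define
$$E_0(y)=\frac{3\omega t_0}{y_0}+y_1-z,\qquad E_i(y)=\frac{3\omega t_i}{y_i}+y_{i-1}+y_i+y_{i+1}-6\quad\hbox{for }i\geq1.$$
We call $y$ a solution if $E_i(y)=0$ for every $i\geq0$, and a supersolution if $E_i(y)\leq0$ for every $i\geq0$.

\begin{proposition}\label{prop-tree}
A supersolution exists if and only if $G_\omega(1/(2z))<\infty$. In that case there is a solution $y$ which lies below every supersolution, and
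$G_\omega(1/(2z))=z\,y_0/3$.
\end{proposition}

\proof Take a quadrangulation with a boundary of length $2\ell$. Add a vertex in the external face and join it to the $\ell$ black corners of this face. We obtain a
quadrangulation of the sphere, which we root at the edge going from the new vertex to the former root corner. The distance from $u$ to the new vertex is $h(u)+1$. There are
$\ell$ faces with labels $(0,1,2,1)$, and none with labels $(0,1,0,1)$. Conversely, if a rooted quadrangulation has no face with labels $(0,1,0,1)$, the corners around the origin
belong to distinct faces, and deleting the origin inverts the construction.

We apply the bijection of Section \ref{sec-quad} and subtract $1$ from all labels. Consider plane trees with nonnegative labels, which vary by at most $1$ along edges, and
with no edge of type $(0,0)$. Give weight $x$ to the edges between labels $0$ and $1$, weight $1/12$ to the other edges, and weight $\omega t_i$ to the vertices with label $i$. Let
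$R_i$ be the total weight of such trees with root label $i$. Then \eqref{no-hit} says that $G_\omega(x)=R_0$, where the term $\ell=0$ comes from the tree with one vertex. Cutting
off the first subtree of the root gives
\begin{align*}
R_0&=\omega t_0+xR_0R_1,\\
R_1&=\omega t_1+R_1\big(xR_0+\tfrac1{12}(R_1+R_2)\big),\\
R_i&=\omega t_i+\tfrac1{12}R_i(R_{i-1}+R_i+R_{i+1}),\qquad i\geq2.
\end{align*}
If $R_0$ is finite, these equations show that every $R_i$ is finite. Moreover, $(R_i)$ is the increasing limit of the iterates of this system started from $0$. It therefore lies
below every positive sequence that satisfies the same relations with $\geq$ in place of $=$. It remains to substitute $x=1/(2z)$, $y_0=6xR_0$, and $y_i=R_i/2$ for $i\geq1$. \endproof

We call $y$ the minimal solution. The equations themselves give the bounds
\begin{equation}\label{apriori}
y_i\leq6\quad(i\geq0),\qquad y_i\geq\omega t_1/2\quad(i\geq1),\qquad y_0\geq3\omega t_1/z.
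\end{equation}

\section{The key estimate}\label{sec-key}

\subsection{The reference solution}

From now on, we assume that
\begin{equation}\label{tail}
\P(\rho\geq i)=c\,i^{-4}+O(i^{-5}),\qquad\hbox{where }0\leq c\leq49/576.
\end{equation}
We define $A\in[0,1/24]$ and $\nu\in[0,1/2]$ by
$$A=\sqrt{1+c}-1,\qquad\nu(1-\nu)=6A.$$
Consider the recursion of the previous section for $\omega=1$, together with its linearization:
\begin{equation}\label{reference}
\frac{3t_i}{r_i}+r_{i-1}+r_i+r_{i+1}=6,\qquad\Big(\frac{3t_i}{r_i^2}-1\Big)\varphi_i=\varphi_{i-1}+\varphi_{i+1}.
\end{equation}

\begin{lemma}\label{lem-infinity}
There are sequences $r$ and $\varphi$ which satisfy \eqref{reference} for all large $i$, and such that, for some $a>0$,
\begin{equation}\label{expansion}
r_i=1+A\,i^{-2}+O(i^{-3}),\qquad\varphi_i=a\,i^\nu+O(i^{\nu-1}),\qquad\varphi_{i+1}-\varphi_i=O(i^{\nu-1}).
\end{equation}
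\end{lemma}

The proof is given in the Appendix. The equations \eqref{reference} can now be solved backwards, and we ask that the result be positive.

\begin{definition}\label{def-phase}
Assume that there are positive sequences $(r_i)_{i\geq0}$ and $(\varphi_i)_{i\geq0}$ which satisfy \eqref{expansion}, and \eqref{reference} for every $i\geq1$. Normalize $\varphi$ by
$\varphi_0=1$, and set
$$m=\frac{3t_0}{r_0^2}-\varphi_1.$$
If $m>0$ and $0<\nu<1/2$, the law of $\rho$ is called \emph{sparse}, and we set $\sigma=2+\nu$. If $m=0$, the law of $\rho$ is called \emph{critical}, and we set $\sigma=3-\nu$. In
both cases, we set
$$\alpha=\frac5\sigma-\frac12,\qquad\beta=\alpha-\frac12=\frac{5-\sigma}{\sigma},\qquad D=\alpha\sigma=5-\frac\sigma2.$$
\end{definition}

Since $\sigma(5-\sigma)=6+\nu(1-\nu)=6\sqrt{1+c}$, this notation agrees with \eqref{param}. Sparse laws have $\alpha\in(3/2,2)$, and critical laws have $\alpha\in[7/6,3/2]$. In both cases
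$2<\sigma\leq3$, so that $D<4$.

\begin{lemma}\label{lem-example}
Let $c\in[0,49/576]$. For $K$ large enough, there is $p_c\in(c(K+2)^{-4},1)$ such that the law \eqref{law} is critical for $p=p_c$. If $0<c<49/576$, this law is sparse for $p<p_c$.
Moreover, $p_c\to1/9$ as $K\to\infty$.
\end{lemma}

\proof Apply Lemma \ref{lem-infinity} to a law with tail exactly $c\,i^{-4}$, and shift the indices by $K$. We get positive sequences $(r_i)_{i\geq1}$ and $(\varphi_i)_{i\geq1}$, which do not
depend on $p$. They satisfy \eqref{expansion}, and \eqref{reference} for the law \eqref{law} and every $i\geq2$. As $K\to\infty$, the numbers $r_1$, $r_2$ and $\varphi_2/\varphi_1$ tend to $1$.

Write $t=t_1=1-p$ and $b=6-r_1-r_2$. The equations for $i=1$ give
$$r_0=b-\frac{3t}{r_1},\qquad\frac{\varphi_0}{\varphi_1}=\frac{3t}{r_1^2}-1-\frac{\varphi_2}{\varphi_1}.$$
For large $K$, we have $r_0>0$ for every $t\in(0,1]$. Consider
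$$M(t)=3t\,\frac{\varphi_0}{\varphi_1}-r_0^2=\Big(\frac{6b}{r_1}-3-\frac{3\varphi_2}{\varphi_1}\Big)\,t-b^2.$$
If $M(t)\geq0$, then $\varphi_0>0$ and $m$ has the same sign as $M(t)$. The affine function $M$ converges to $18t-16$ as $K\to\infty$, and we let $1-p_c$ be its zero. \endproof

It is thus enough to prove Theorems \ref{main-th} and \ref{ambient-th} for a sparse or critical law, and we fix such a law in the rest of the paper.

\subsection{Perturbing the reference solution}

Set $z_*=3t_0/r_0+r_1$. Then $r$ is a solution for $\omega=1$ and $z=z_*$. Define a symmetric operator $H$ on sequences indexed by $\Z_+$ by
$$(Hv)_0=\frac{3t_0}{r_0^2}\,v_0-v_1,\qquad(Hv)_i=\Big(\frac{3t_i}{r_i^2}-1\Big)v_i-v_{i-1}-v_{i+1}\quad\hbox{for }i\geq1.$$
We have $H\varphi=m\,\mathbf{1}_{\{0\}}$. If $z=z_*+s$, $\omega=1-\ve$ and $y=r-v$, a direct calculation gives
\begin{equation}\label{master}
E_i(y)=(Hv)_i+\Theta_i-\frac{3\ve t_i}{y_i}-s\,\mathbf{1}_{\{i=0\}},\qquad\hbox{where }\ \Theta_i=\frac{3t_i\,v_i^2}{r_i^2\,y_i}.
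\end{equation}

\begin{lemma}\label{key-lem}
Let $\omega=1$ and $z=z_*+s$ with $s>0$, and let $y=r-v$ be the minimal solution. As $s\to0$,
$$v_0=\begin{cases}s/m-(C+o(1))\,s^\beta&\hbox{if }\beta>1,\\
s\,(C\log(1/s)+c_1+o(1))&\hbox{if }\beta=1,\\
(C+o(1))\,s^\beta&\hbox{if }\beta<1,\end{cases}$$
for some $C>0$ and $c_1\in\mathbb{R}$.
\end{lemma}

\proof We take $s\leq1$, and the constants below do not depend on $s$. Since $r$ is a supersolution, $y$ exists and $v\geq0$. By \eqref{apriori}, $v$ is bounded and $\Theta_i\asymp v_i^2$.

\medskip
\noindent{\bf First step.} We use the ground state transform. Set
$$w_i=v_i/\varphi_i,\qquad F_i=\varphi_i\varphi_{i+1}(w_i-w_{i+1})=\varphi_{i+1}v_i-\varphi_iv_{i+1}.$$
For $i\geq1$, \eqref{master} gives $F_{i-1}-F_i=-\varphi_i(Hv)_i=\varphi_i\Theta_i$. Thus $F$ is nonincreasing. If some $F_i$ were negative, $v_j$ would grow at least like $j^{1-\nu}$, whereas $v$
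is bounded. If the limit of $F$ were positive, $w$ would become negative, because $\sum(\varphi_j\varphi_{j+1})^{-1}=\infty$. Hence $F$ decreases to $0$, and $w$ is nonincreasing. Since
$\sum\varphi_j^3w_j^2\leq C\sum\varphi_j\Theta_j<\infty$, the limit of $w$ is also $0$. Therefore
\begin{equation}\label{flux}
F_i=\sum_{j>i}\varphi_j\Theta_j,\qquad w_i=\sum_{j\geq i}\frac{F_j}{\varphi_j\varphi_{j+1}}.
\end{equation}
Let $J=\sum_{j\geq0}\varphi_j\Theta_j=\Theta_0+F_0$. The equation \eqref{master} for $i=0$ reads
\begin{equation}\label{balance}
s=m\,v_0+J.
\end{equation}
In particular $0<J\leq s$, since $J=0$ would force $v=0$ and $s=0$.

\medskip
\noindent{\bf Second step.} We prove a bound of Keller-Osserman type. For $1\leq i\leq j<2i$, the first formula in \eqref{flux} gives $F_j\geq C^{-1}i^{1+3\nu}w_{3i}^2$. The second one then gives
$w_i\geq C^{-1}i^{2+\nu}w_{3i}^2$. In other words, the numbers $x_i=i^{2+\nu}w_i$ satisfy $x_{3i}^2\leq Cx_i$. As $x_1$ is bounded, so is the sequence $(x_{3^k})_{k\geq0}$. By the monotonicity of $w$ and
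\eqref{flux},
\begin{equation}\label{KO}
w_i\leq C\,i^{-2-\nu},\qquad v_i\leq C\,i^{-2},\qquad F_i\leq C\,i^{\nu-3}.
\end{equation}
It follows that $\Theta_i=(3+o(1))v_i^2$ as $i\to\infty$, uniformly in $s$.

\medskip
\noindent{\bf Third step.} We rescale. Let $L=J^{-1/(3-\nu)}$, which tends to infinity as $s\to0$. For $x>0$, set
$$f_L(x)=F_{\lfloor Lx\rfloor}/J,\qquad U_L(x)=L^{2+\nu}\,w_{\lfloor Lx\rfloor}.$$
From $F_j\leq J$, \eqref{KO} and \eqref{flux}, we get $L^{2+\nu}w_i\leq C\log(2+L/(i+1))$. Inserting this in $J-F_i=\sum_{j\leq i}\varphi_j\Theta_j$, we obtain
\begin{equation}\label{near-zero}
0\leq1-\frac{F_i}{J}\leq C\,\frac{i+1}{L}\,\log^2\Big(2+\frac{L}{i+1}\Big)\qquad\hbox{for }i\leq L.
\end{equation}
The functions $f_L$ are monotone and take values in $[0,1]$. From any sequence of values of $s$ tending to $0$, we can thus extract a subsequence along which $f_L$ converges pointwise to a function
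$f$. By \eqref{flux}, \eqref{KO} and dominated convergence, $U_L$ then converges to a function $U$, and
\begin{equation}\label{limit-system}
U(x)=a^{-2}\int_x^\infty u^{-2\nu}f(u)\,\dd u,\qquad f(x)=3a^3\int_x^\infty u^{3\nu}\,U(u)^2\,\dd u.
\end{equation}
As $x\to0$, we also have $1-f(x)=O(x\log^2(1/x))$ and $U(x)=O(\log(1/x))$.

These properties determine $(f,U)$. Indeed, for two such pairs, the function $(f_1-f_2)(U_1-U_2)$ tends to $0$ at $0$ and at $\infty$, and its derivative is
$$-a^{-2}x^{-2\nu}(f_1-f_2)^2-3a^3x^{3\nu}(U_1+U_2)(U_1-U_2)^2.$$
This derivative must vanish identically, so that $f_1=f_2$. Hence $f_L\to f$ as $s\to0$, without extraction.

\medskip
\noindent{\bf Fourth step.} We use the second formula in \eqref{flux} for $i=0$, recalling that $v_0=w_0$. If $\nu<1/2$, dominated convergence gives
$$v_0\sim U(0)\,L^{-2-\nu}=U(0)\,J^{(2+\nu)/(3-\nu)},\qquad\hbox{where }\ U(0)=a^{-2}\int_0^\infty u^{-2\nu}f(u)\,\dd u\in(0,\infty).$$
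In the sparse case, this reads $J\sim Cv_0^\beta$ with $\beta>1$, and \eqref{balance} gives the first line of the lemma. In the critical case $J=s$, and we get the third line.

If $\nu=1/2$, the law is critical, $J=s$ and $\beta=1$. We write
$$\frac{v_0}{J}=\sum_{j<L}\frac1{\varphi_j\varphi_{j+1}}+\sum_{j\geq0}\frac{F_j/J-\mathbf{1}_{\{j<L\}}}{\varphi_j\varphi_{j+1}}.$$
By \eqref{expansion}, the first sum is $a^{-2}\log L$ plus a convergent term. By \eqref{KO} and \eqref{near-zero}, the second sum converges to
$a^{-2}\int_0^\infty(f(u)-\mathbf{1}_{\{u<1\}})u^{-1}\dd u$, which is finite. Since $L=s^{-2/5}$, this gives the second line. \endproof

\section{Proof of Theorem \ref{main-th}}\label{sec-proof1}

By \eqref{law-cluster} and (B4), we only have to check \eqref{nongeneric}. Let $x_*=1/(2z_*)$, and set
$$g(u)=G_1(x_*(1-u))=\sum_{\ell\geq0}a_\ell\,(1-u)^\ell,\qquad\hbox{where }\ a_\ell=t_1^{\ell+1}W_\ell(\bq)\,x_*^\ell.$$
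Proposition \ref{prop-tree} gives $g(u)=(z_*+s)(r_0-v_0)/3$, with $s=z_*u/(1-u)$. In particular, $g(0)=z_*r_0/3$ by monotone convergence. Since $\beta<2$, Lemma \ref{key-lem} shows that, for every
$\lambda>0$,
$$\frac{g(\lambda u)-\lambda g(u)+(\lambda-1)g(0)}{u^\beta}\ \longrightarrow\ \begin{cases}C(\lambda^\beta-\lambda)&\hbox{if }\beta>1,\\
C\lambda\log\lambda&\hbox{if }\beta=1,\\ C(\lambda-\lambda^\beta)&\hbox{if }\beta<1,\end{cases}$$
as $u\to0$. The left-hand side is a convex function of $\lambda$ with a concave derivative, so the convergence can be differentiated twice. In all three cases, we get
$$g''(u)\sim C\,u^{\beta-2}\qquad\hbox{as }u\to0.$$
Hence $x_*$ is the radius of convergence of $G_1$, that is,
\begin{equation}\label{zstar}
z(1)=z_*.
\end{equation}
By \eqref{radius}, we then have $a_\ell=t_1W_\ell(\bq)(4Z)^{-\ell}$, which is nonincreasing by (B2). Karamata's theorem gives $\sum_{\ell\leq N}\ell^2a_\ell\sim CN^{2-\beta}$, and by monotonicity
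$a_\ell\sim C\ell^{-1-\beta}$. Since $\binom{2\ell}{\ell}\sim4^\ell/\sqrt{\pi\ell}$, formula \eqref{disk} becomes
$$\int_0^1x^\ell(1-g'_\mu(x))\,\dd x\sim C\,\ell^{-\alpha}.$$
A second application of Karamata's theorem gives
$$g_\mu(x)-x=\int_x^1(1-g_\mu'(u))\,\dd u\sim C\,(1-x)^\alpha\qquad\hbox{as }x\uparrow1.$$
This is \eqref{nongeneric}, and Theorem \ref{main-th} follows. \hfill$\square$

\section{The volume estimate}\label{sec-volume}

\subsection{The volume of a typical face}

\begin{lemma}\label{lem-shift}
As $\ve\to0$, we have $z_*-z(1-\ve)\asymp\ve^{\sigma/4}$.
\end{lemma}

\proof Let $\omega=1-\ve$ and $L=\lceil\ve^{-1/4}\rceil$. Set $S_i=\sum_{j<i}(\varphi_j\varphi_{j+1})^{-1}$, so that $H(\varphi S)=-\mathbf{1}_{\{0\}}$. We define two sequences $\chi$ and $\xi$ by
$$\begin{array}{lll}
\chi_i=\varphi_i(1+mS_i),\quad&\xi_i=\varphi_i/m\quad&\hbox{in the sparse case,}\\
\noalign{\smallskip}
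\chi_i=\varphi_i,&\xi_i=\varphi_i(S_L-S_i)\quad&\hbox{in the critical case.}
\end{array}$$
In both cases $H\chi=0$, $\chi_0=1$ and $H\xi=\mathbf{1}_{\{0\}}$. It follows from \eqref{expansion} that
\begin{gather*}
\chi_i\asymp(i+1)^{3-\sigma},\qquad|\chi_{i+1}-\chi_i|\leq C\chi_i/(i+1),\\
|\xi_i|\leq CL^{\sigma-2}\ \hbox{ for }i\leq3L,\qquad|\xi_{i+1}-\xi_i|\leq CL^{\sigma-3}\ \hbox{ for }L/2\leq i\leq3L.
\end{gather*}
We will cut off these sequences with the help of the following identity, valid for $i\geq1$ and any sequences $\theta$ and $\eta$:
\begin{equation}\label{commutator}
\begin{split}
(H(\theta\eta))_i-\theta_i(H\eta)_i={}&-\eta_i(\theta_{i+1}-2\theta_i+\theta_{i-1})\\
&-(\eta_{i+1}-\eta_i)(\theta_{i+1}-\theta_i)-(\eta_i-\eta_{i-1})(\theta_i-\theta_{i-1}).
\end{split}
\end{equation}

For the lower bound, we build a supersolution. Let $\theta_i=\theta(i/L)$, where $\theta$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\delta\in(0,1)$, take $s=-\delta L^{-\sigma}$ and
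$v=s\,\theta\xi$. Then $|v_i|\leq C\delta L^{-2}$, so that $y=r-v$ is bounded above and below by positive constants when $L$ is large. By \eqref{commutator},
$|(Hv)_i-s\mathbf{1}_{\{i=0\}}|\leq C\delta L^{-4}$. Moreover, $\Theta_i\leq C\delta^2L^{-4}$ and $3\ve t_i/y_i\geq C^{-1}L^{-4}$. For a small fixed $\delta$, \eqref{master} shows that $y$ is a supersolution. Thus
$z(\omega)\leq z_*-\delta L^{-\sigma}$.

For the upper bound, let $z=z_*+s\in(z(\omega),z_*]$, and let $y=r-v$ be the minimal solution. By \eqref{apriori}, $v$ is bounded, $\Theta_i\geq C^{-1}v_i^2$ and $3\ve t_i/y_i\leq CL^{-4}$. This time we let $\theta$ be a
smooth positive function, equal to $1$ on $[0,1]$ and to $e^{-x}$ on $[2,\infty)$, and we set $\psi_i=\theta(i/L)\chi_i$. Then $(H\psi)_i=0$ for $i<L$, and \eqref{commutator} gives $|(H\psi)_i|\leq CL^{-2}\psi_i$ for
every $i$. We multiply \eqref{master} by $\psi_i$, sum over $i$, and use the symmetry of $H$. This gives
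$$s\geq\sum_{i\geq0}\psi_i\big(C^{-1}v_i^2-CL^{-2}|v_i|-CL^{-4}\big)\geq-C'L^{-4}\sum_{i\geq0}\psi_i\geq-C''L^{-\sigma}.$$
Hence $z(\omega)\geq z_*-C''L^{-\sigma}$. \endproof

Let $(k,X)$ be the following random pair. The variable $k$ has law $\mu$. If $k=0$, then $X=0$. Otherwise, $X$ is the volume of a filling of half-perimeter $k$, chosen with probability proportional to its weight. We set
$\gamma=D/4$, so that $\gamma<1$.

\begin{proposition}\label{prop-tail}
We have $\P(X>x)\asymp x^{-\gamma}$ for $x\geq1$.
\end{proposition}

\proof Let $\omega=1-\ve$ and $\zeta=Z_\omega/Z$. By \eqref{radius} and \eqref{zstar}, $\zeta=z(\omega)/(\omega z_*)$. As $\sigma<4$, Lemma \ref{lem-shift} gives $1-\zeta\asymp\ve^{\sigma/4}$ for small $\ve$. The equation for
$Z_\omega$ in (B1) can be written as $\zeta=\E[\zeta^k\omega^X]$. Hence, by \eqref{nongeneric},
$$\E[\zeta^k(1-\omega^X)]=g_\mu(\zeta)-\zeta\asymp(1-\zeta)^\alpha\asymp\ve^\gamma.$$
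The factor $\zeta^k$ is bounded below on the event $\{k\leq(1-\zeta)^{-1}\}$, and the complement of this event has probability at most $C(1-\zeta)^\alpha$. Therefore
$$\E[1-(1-\ve)^X]\asymp\ve^\gamma.$$
Taking $\ve=1/x$ gives the upper bound of the proposition, and then $\E[X\wedge x]\leq Cx^{1-\gamma}$. Taking $\ve=\delta/x$, we get
$$C^{-1}\delta^\gamma x^{-\gamma}\leq\frac\delta x\,\E[X\wedge x]+\P(X>x)\leq C\delta\,x^{-\gamma}+\P(X>x).$$
The lower bound follows by fixing $\delta$ small enough. \endproof

\subsection{The faces of a large cluster}

Let $e(\cc)$ be the number of edges of $\cc$. Let $X_{(1)}\geq X_{(2)}\geq\cdots$ be the volumes of the fillings of its faces, completed by zeros. Their sum is $|Q|$.

\begin{lemma}\label{lem-faces}
We have $\P(\#\cc=n)\asymp n^{-2-1/\alpha}$ for large $n$. Under $\P(\cdot\mid\#\cc=n)$, the variables $e(\cc)/n$, $|Q|/n^{1/\gamma}$ and $n^{1/\gamma}/X_{(3)}$ are bounded in probability as $n\to\infty$.
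\end{lemma}

\proof Let $(k_j,X_j)_{j\geq1}$ be independent copies of $(k,X)$. Cut this sequence after each index $j$ such that $k_j=0$. This gives independent blocks with the same law and with geometric lengths. Let $Y_l$ be the sum of the numbers
$k_j-1$ over the $l$-th block, and $T_N=Y_1+\cdots+Y_N$. The variable $Y_1$ is at least $-1$, is centered, and has a tail equivalent to $Cx^{-\alpha}$. It takes the values $-1$ and $0$ with positive probability, because $\mu(2)>0$. The local
limit theorem \cite[Theorem 4.2.1]{IL} gives
\begin{equation}\label{llt}
\P(T_N=-1)\asymp N^{-1/\alpha},\qquad\sup_j\P(T_N=j)\leq CN^{-1/\alpha}.
\end{equation}

Take $N=n-1$. The Galton-Watson tree whose offspring numbers in depth-first order are $k_1,k_2,\ldots$ has $N$ leaves if and only if $T$ first hits $-1$ at time $N$. By the cyclic lemma, this event has probability $\P(T_N=-1)/N$. The first
assertion now follows from \eqref{law-cluster} and (B3).

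The cyclic lemma, (B3) and Proposition \ref{prop-boltz} also show that, under $\P(\cdot\mid\#\cc=n)$, the volumes of the fillings are distributed, as a multiset, like the nonzero $X_j$ of the first $N$ blocks under $\P(\cdot\mid T_N=-1)$. By
\eqref{llt}, under this conditioning, the law of the first $\lceil N/2\rceil$ blocks has a bounded density with respect to their unconditioned law. The same holds for the last $\lceil N/2\rceil$ blocks. It is therefore enough to argue without the
conditioning.

The total length of $N$ blocks has mean $CN$. This bounds the number of faces, and hence $e(\cc)$ by Euler's formula. By Wald's identity and Proposition \ref{prop-tail}, the probability that the sum of the $X_j$ over $N$ blocks exceeds $x$ is at most
$CN\,\E[X\wedge x]/x\leq C'Nx^{-\gamma}$. Finally, among $\lceil N/2\rceil$ blocks, the number of those whose first $X_j$ exceeds $\delta n^{1/\gamma}$ is binomial, with mean at least $C^{-1}\delta^{-\gamma}$ for large $n$. This number is at least $3$ with
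probability close to $1$ when $\delta$ is small. \endproof

\section{Proof of Theorem \ref{ambient-th}}\label{sec-proof2}

Write $\P_n=\P(\cdot\mid n\leq\#\cc<2n)$ and $L=n^{1/D}$, so that $n^{1/\gamma}=L^4$. Let $\bQ$ stand for the quadrangulation with its colors and its radii, but without its root. The law $\P$ is invariant under re-rooting at a uniform edge, oriented from
its black endpoint. Hence, for every nonnegative function $\Phi$,
\begin{equation}\label{reroot}
\E\big[\Phi(\bQ,\cc)\,\mathbf{1}_{\{\cc\neq\varnothing\}}\big]=\E\Big[\sum_{\cc'}\frac{e(\cc')}{2|Q|}\,\Phi(\bQ,\cc')\Big],
\end{equation}
where the sum is over all vacant clusters.

Let $\delta\in(0,1)$. We say that a cluster $\cc'$ is \emph{good} if $n\leq\#\cc'<2n$, $e(\cc')\leq n/\delta$, $|Q|\leq L^4/\delta$, and $\cc'$ has at least three \emph{heavy} faces, that is, faces containing at least $\delta L^4$ quadrangles. By Lemma
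\ref{lem-faces},
\begin{equation}\label{good}
\lim_{\delta\to0}\liminf_{n\to\infty}\P_n(\cc\hbox{ is good})=1.
\end{equation}

We claim that the number $M$ of good clusters is at most $\delta^{-2}$. The good clusters are disjoint connected subsets of the sphere. Call the components of the complement of their union regions. The incidence graph between good clusters and regions is a tree,
which we root at a region. The faces of a good cluster correspond to its neighbors in this tree. Each good cluster thus has at least two children that correspond to heavy faces. Among these $2M$ or more regions, at most $M$ are the parent of a good cluster. The other
ones are leaves of the tree, so they are pairwise disjoint heavy faces. This gives $M\delta L^4\leq|Q|$, which proves the claim.

Let $\mathcal{A}$ be an event that depends only on $\bQ$. By \eqref{reroot} and the claim,
$$\P(\mathcal{A},\ \cc\hbox{ is good})\leq\delta^{-4}\,n\,L^{-4}\,\P(\mathcal{A},\ |Q|\geq\delta L^4).$$
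We have $\P(n\leq\#\cc<2n)\asymp n^{-1-1/\alpha}$ and $\P(|Q|\geq\delta L^4)\leq C\delta^{-3/2}L^{-6}$. The powers of $L$ cancel exactly, because
\begin{equation}\label{cancel}
n^{2+1/\alpha}=L^{2D+\sigma}=L^{10}.
\end{equation}
We conclude that there is a constant $C_\delta$ such that, for large $n$,
\begin{equation}\label{contiguity}
\P_n(\mathcal{A},\ \cc\hbox{ is good})\leq C_\delta\,\P(\mathcal{A}\mid|Q|\geq\delta L^4).
\end{equation}

Under $\P(\cdot\mid|Q|\geq\delta L^4)$, the rescaled quadrangulation converges to the standard Brownian sphere. By \eqref{good} and \eqref{contiguity}, its laws under $\P_n$ are tight. Moreover, each limit point is the sum of a measure with bounded density with respect to the law of the
Brownian sphere and of a measure with arbitrarily small mass. This proves (ii).

We turn to (i). The assertion about $|Q|$ is contained in Lemma \ref{lem-faces}. The assertion about $\diam_\cc(\cc)$ follows from Theorem \ref{main-th}, since $\mathcal{S}_\alpha$ has a positive and finite diameter and $n^{1/(2\alpha)}=L^{5/(2\alpha+1)}$. The upper bound on
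$\diam_Q(\cc)$ follows from (ii).

For the lower bound, note that a filling of volume $X$ and half-perimeter $k$ has $X-k+1$ inner vertices. If $\cc$ is good, the half-perimeters of its faces are at most $e(\cc)\leq n/\delta$, which is $o(L^4)$ because $D<4$. For large $n$, each heavy face thus contains at least
$\delta L^4/2\geq\delta^2|Q|/2$ inner vertices. If in addition $\diam_Q(\cc)\leq\ve\delta^{1/4}L$, the event $\mathcal{A}_{\ve,\delta^2/2}$ of Lemma \ref{no-neck} occurs. By that lemma and \eqref{contiguity},
$$\lim_{\ve\to0}\limsup_{n\to\infty}\P_n\big(\diam_Q(\cc)\leq\ve\delta^{1/4}L,\ \cc\hbox{ is good}\big)=0.$$
Together with \eqref{good}, this completes the proof. \hfill$\square$

\medskip
We end with a statement in which only the quadrangulation is conditioned.

\begin{corollary}\label{largest}
Let $\cc_{\max}$ be a vacant cluster with the largest number of vertices. Under $\P(\cdot\mid|Q|\geq N)$, the variables $N^{-D/4}\#\cc_{\max}$ are tight, and the probability of the event $\{\#\cc_{\max}\geq N^{D/4}\}$ is bounded away from $0$ as $N\to\infty$. For $\ve>0$, consider the law of
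$\cc_{\max}$, rescaled as in Theorem \ref{main-th}, on the event $\{\#\cc_{\max}\geq\ve N^{D/4}\}$. These measures are tight, and their limit points are absolutely continuous with respect to the law of $\mathcal{S}_\alpha$.
\end{corollary}

\proof Let $\mathcal{B}$ be a set of unrooted maps, let $B\geq1$, and let $n$ be large. A cluster with at least $n$ vertices has at least $n-1$ edges. We apply \eqref{reroot} on the event $\{|Q|\leq BN\}$, and use Lemma \ref{lem-faces} and \eqref{cancel}. This gives
$$\P\big(\#\cc_{\max}\geq n,\ \cc_{\max}\in\mathcal{B}\ \big|\ |Q|\geq N\big)\leq CB^{-3/2}+CB\,\Big(\frac{N^{D/4}}{n}\Big)^{2+1/\alpha}\,\P(\cc\in\mathcal{B}\mid\#\cc\geq n).$$
The tightness of $N^{-D/4}\#\cc_{\max}$ follows, and so does the last assertion, by Theorem \ref{main-th}. For the lower bound, fix $\delta$ such that $\P_n(\cc\hbox{ is good})\geq1/2$ for large $n$. Let $n$ be the smallest integer such that $\delta n^{4/D}\geq N$, and apply \eqref{contiguity}
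to $\mathcal{A}=\{\#\cc_{\max}\geq n\}$. \endproof

\section*{Appendix}

\subsection*{Proof of Lemma \ref{lem-infinity}}

Write $r_i=1+u_i$ and $\tau_i=1-t_i$. The first equation in \eqref{reference} is equivalent to
$$u_{i+1}-2u_i+u_{i-1}=\frac{3(\tau_i-u_i^2)}{1+u_i}.$$
It holds for $i>i_0$ if $(u_i)_{i\geq i_0}$ is a fixed point of the mapping
$$(\Lambda u)_i=\sum_{j>i}(j-i)\,\frac{3(\tau_j-u_j^2)}{1+u_j}.$$
Let $u_i^0=Ai^{-2}$. Since $3(c-A^2)=6A$, \eqref{tail} gives $|(\Lambda u^0)_i-u^0_i|\leq C_0\,i^{-3}$ for some constant $C_0$. We use the norm $\|u\|=\sup_{i\geq i_0}i^3|u_i|$, and consider the set $\{\|u-u^0\|\leq2C_0\}$. On this set, the derivative of $3(\tau_j-u_j^2)/(1+u_j)$ with respect to $u_j$ is
at most $(6A+o(1))j^{-2}$ in absolute value, as $i_0\to\infty$. We also have $\sum_{j>i}(j-i)j^{-5}\sim i^{-3}/12$. The Lipschitz constant of $\Lambda$ on this set is therefore at most $A/2+o(1)$, which is less than $1/2$ for large $i_0$. Hence $\Lambda$ maps this set into itself and has a fixed point there. This
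gives $r$.

Next, $3t_i/r_i^2-1=2-6Ai^{-2}+O(i^{-3})$. Since $\nu(1-\nu)=6A$, it follows that
$$e_i:=\frac{3t_i}{r_i^2}-1-\frac{(i+1)^\nu+(i-1)^\nu}{i^\nu}=O(i^{-3}).$$
If we write $\varphi_i=i^\nu\eta_i$, the second equation in \eqref{reference} becomes
$$(i(i+1))^\nu(\eta_{i+1}-\eta_i)-((i-1)i)^\nu(\eta_i-\eta_{i-1})=e_i\,i^{2\nu}\eta_i.$$
It holds for $i>i_1$ provided that, for every $i\geq i_1$,
$$\eta_i=1+\sum_{l\geq i}(l(l+1))^{-\nu}\sum_{j>l}e_j\,j^{2\nu}\eta_j.$$
The term of index $l$ in the outer sum is at most $Cl^{-2}\sup_j|\eta_j|$ in absolute value. For large $i_1$, the right-hand side is thus a contraction on bounded sequences. Its fixed point satisfies $\eta_i=1+O(i^{-1})$ and $\eta_{i+1}-\eta_i=O(i^{-2})$. This gives \eqref{expansion} with $a=1$.

\end{document}
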